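\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qab}{\mathbb{Q}^{\rm ab}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\git}{/\!\!/}

\title{Rigid tuples and Galois realizations of simple groups}
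\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite simple group, with the possible exception of the large Ree groups, is the Galois group of a regular extension of $\Qab(x)$. The principal cases are the Suzuki groups and the groups $E_8(2^n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple algebraic group and let $g_1,\ldots,g_n\in G$ have product $1$. This tuple is \emph{rigid} if every nearby tuple with product $1$ and entries in the same conjugacy classes is conjugate to it. Marion's conjecture, now a theorem \cite{JLM,LM}, limits the finite groups of Lie type that are generated by rigid triples of given orders. The inverse Galois problem poses the opposite question: the finite group is given, and one wants a generating tuple that is determined by its classes.

Call a finite group \emph{regular over} a field $K$ if it is the Galois group of an extension of $K(x)$ in which $K$ is algebraically closed. Write $\zeta_d$ for a primitive $d$th root of unity, and $\Qab$ for the field generated by all the $\zeta_d$. A central aim of the rigidity method has been to show that all finite simple groups are regular over $\Qab$. We reach this aim for all but one family.

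\begin{thm}\label{thm:main}
Let $S$ be a finite simple group which is not isomorphic to ${}^2F_4(2^{2m+1})$ for any $m\ge1$. Then $S$ is regular over $\Qab$. In particular, $S$ is a Galois group over $\Qab$.
\end{thm}

The second assertion follows from the first because $\Qab$ is Hilbertian. The first is known for cyclic, alternating, sporadic and classical groups, for the Tits group, and for exceptional groups in odd characteristic \cite[Chapters I and II]{MM}. So Theorem~\ref{thm:main} is a consequence of the next three results.

\begin{thm}\label{thm:suzuki}
Let $q=2^{2m+1}\ge8$. Then the Suzuki group $\Sz(q)$ is regular over $\Q(\zeta_{q-1}+\zeta_{q-1}^{-1})$.
\end{thm}

\begin{thm}\label{thm:e8}
Let $q$ be a power of $2$. Then $E_8(q)$ is generated by a rigid triple of elements of orders $2$, $5$ and $q^7+1$, and is regular over $\Q(\zeta_{q^7+1})$.
\end{thm}

The proof for $E_8$ uses a family of rigid triples in $E_7$. The construction of that family is uniform, and it also covers the remaining groups.

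\begin{thm}\label{thm:rest}
Let $q$ be a power of $2$. Then the simple groups $G_2(q)$ $(q\ge4)$, ${}^3D_4(q)$, $F_4(q)$, $E_6(q)$, ${}^2E_6(q)$ and $E_7(q)$ are regular over $\Qab$.
\end{thm}

\begin{rem}
The rigidity method is due to Belyi, Fried, Matzat and Thompson. Belyi \cite{Belyi} applied it to the classical groups and Malle \cite{Malle} to the exceptional groups. Some exceptional groups in characteristic $2$ are already treated in \cite[Chapter II]{MM}, among them $\Sz(8)$, some other groups of small rank, and $F_4(q)$ and $E_8(q)$ for $q$ an odd power of $2$. Triples containing a root element and a generator of a cyclic torus go back to Malle, who counts them using characters. We use no character values. Instead we combine the tangent space calculation of Litterick and Martin \cite{LM} with the integrality theorem of Klevdal and Patrikis \cite{KP}, which extends work of Esnault and Groechenig. The triples with which Yun \cite{Yun} and Guralnick and Malle \cite{GM2} realize $E_8(p)$ cannot be used here, since two of their three classes degenerate to involutions in characteristic $2$.
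\end{rem}

\begin{rem}
Suzuki groups need a different idea. The class in the algebraic group $\Sp_4$ of a non-trivial element of $\Sz(q)$ has dimension $6$ if the element is an involution, and $8$ otherwise. So a tuple whose class dimensions add up to $2\dim\Sp_4$ generates a dihedral group. We obtain $\Sz(q)$ as a decomposition group at a branch point in a family of covers with group $\Sp_4(q).2$. We have not found a similar family for $F_4(q).2$, and the groups ${}^2F_4(q)$ with $q\ge8$ remain open.
\end{rem}

\section{Varieties of pairs}

Except in Section~\ref{sec:suzuki}, $G$ is a simply connected Chevalley group over $\Z$ of one of the types in the table below. We identify it with its group of points over $k$, where $k=\C$ or $\overline{\F}_p$. Let $\g$ be its Lie algebra, $r$ its rank, $T$ a split maximal torus, $W$ the Weyl group, and $\chi\colon G\to T/W\cong\mathbb{A}^r$ the Steinberg map. We write ${}^gx=gxg^{-1}$, and $x_{ss}$ for the semisimple part of $x$. Let $\cO$ be the class of long root elements, so that $\Ob=\cO\cup\{1\}$. Let $L$ be the connected reductive subgroup containing $T$ whose roots are those of height divisible by $5$.
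\[
\begin{array}{c|cccccc}
G&G_2&D_4&F_4&E_6&E_7&E_8\\ \hline
\text{roots of }L&A_1&A_1&A_2\tilde A_1&A_2A_1A_1&A_3A_2A_1&A_4A_4\\
\dim L&4&6&12&16&27&48\\
\dim\cO&6&10&16&22&34&58
\end{array}
\]
A tilde indicates short roots. Note that $\dim\cO-\dim L$ equals $r$, except in type $E_8$, where it equals $r+2$.

We use the following known facts.

\smallskip
(F1) The $G$-orbit of a pair in $G\times G$ is closed if and only if the pair generates a $G$-completely reducible subgroup \cite{BMR}. This includes the case of a $G$-irreducible subgroup, that is, one lying in no proper parabolic subgroup. Over $\C$ it means that the Zariski closure is reductive. The ring $\cR=\Z[G\times G]^G$ separates closed orbits in every characteristic \cite[Theorem 3]{Seshadri}.

\smallskip
(F2) Let $H=\langle g_1,\ldots,g_n\rangle\le G$. After right translation, the differential at the identity of the map $(x_i)\mapsto{}^{x_1}g_1\cdots{}^{x_n}g_n$ has image $[\g,H]$ \cite[\S3]{LM}. Over $\C$, the Killing form shows that $[\g,H]=\g$ if and only if $C_G(H)$ is finite.

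\smallskip
(F3) Suppose that $g_1g_2g_3=1$ in $\GL(V)$, and that the $g_i$ have no common non-zero fixed vector in $V$ or in $V^*$. Then $\sum\dim[V,g_i]\ge2\dim V$ \cite{Scott}.

\smallskip
(F4) A long root element of $G$ lying in a subsystem subgroup is a root element of one of its simple factors \cite[Proposition 1.13]{LLS}. Two long root elements either generate a unipotent group or lie in a long root subgroup $\SL_2$. In particular, if they lie in a group of Lie type over $\F_q$ and their product is semisimple, then its order divides $q^2-1$.

\smallskip
(F5) Let $H=\langle u,y\rangle$ be finite. Suppose that every generating pair $(u',y')$ with $u',y',u'y'$ conjugate to $u,y,uy$ is conjugate to $(u,y)$. Let $K\subseteq\Qab$ contain all character values at $u$, $y$ and $uy$. Then $H/Z(H)$ is the group of a regular Galois extension of $K(x)$ which is unramified outside $0,1,\infty$, with inertia groups generated by the images of $u,y,uy$ \cite[\S I.4]{MM}.

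\smallskip
If $G\ne E_8$ then $L$ is a Levi subgroup. In this case let $Z=Z(L)^\circ$ and let $P=LU$ be any parabolic subgroup with Levi factor $L$. For $z\in Z$ and $t\in G$ define the closed $G$-stable set
\[
\Sigma(z,t)=\{(u,y)\in\Ob\times(zU)^G\mid\chi(uy)=\chi(t)\}.
\]
Our first geometric result is an analogue of Levelt's theorem on hypergeometric groups.

\begin{thm}\label{thm:levelt}
Let $G\ne E_8$ and $k=\overline{\F}_p$. For all $z\in Z$ and $t\in G$, the set $\Sigma(z,t)$ contains exactly one closed $G$-orbit.
\end{thm}

If $G=E_8$ then $Z(L)$ is generated by an element $s$ of order $5$ with $C_G(s)=L$, and $s$ is conjugate to its non-trivial powers.

\begin{thm}\label{thm:subreg}
Let $G=E_8$ and $k=\overline{\F}_p$ with $p\ne5$. Let $F$ be the standard Frobenius map with $G^F=E_8(q)$, and let $t\in G^F$ be semisimple with $\dim C_G(t)=10$. Put $\Sigma=\{(u,y)\in\Ob\times s^G\mid uy\in t^G\}$.\smallskip\\
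(a) Some pair in $\Sigma$ is fixed by $F$ and has a closed orbit.\smallskip\\
(b) Any two pairs in $\Sigma$ which generate $G^F$ are conjugate under $G^F$.
\end{thm}

These two theorems are proved in Sections~\ref{sec:int} and~\ref{sec:e8}. First we derive their consequences for finite groups.

\begin{proof}[Proof of Theorem~\ref{thm:rest}]
Let $k=\overline{\F}_2$ and $q=2^n$, and write the simple group as $S=G^F/Z(G^F)$. Here $Z(G)=1$ except in type $E_6$. Put $\widetilde S=\{g\in G\mid g^{-1}F(g)\in Z(G)\}$, so that $\widetilde S/Z(G)$ is the group of inner-diagonal automorphisms of $S$. Choose $t\in\widetilde S$ whose image generates a self-centralizing cyclic maximal torus of the order shown.
\[
\begin{array}{l|l|l}
S&\text{order of torus}&\text{maximal overgroups}\\ \hline
G_2(q)&q^2+\epsilon q+1\quad(3\mid q+\epsilon)&\SL_3^\epsilon(q).2,\ \text{and }\PSL_2(13)\text{ if }q=4\\
{}^3D_4(q)&q^4-q^2+1&\langle t\rangle.4\\
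F_4(q)&q^4+1&\Sp_8(q)\\
E_6^\epsilon(q)&q^6+\epsilon q^3+1&\PSL_3^\epsilon(q^3).3\\
E_7(q)&(q+1)(q^6-q^3+1)&N_G(E_6T_1)^F
\end{array}
\]
The last column gives the maximal subgroups of $S$ that contain the intersection of this torus with $S$. For $F_4(q)$ these are the only groups in the list of \cite{Craven} whose order is divisible by a primitive prime divisor of $2^{8n}-1$. The other rows are from \cite[Proposition 2.11]{GM1}.

Write $F(t)=ct$ with $c\in Z(G)$. After conjugating $L$ we may take $L$ and $P$ to be standard and $F$-stable. We now choose $z\in Z$ such that $F$ maps $(zU)^G$ to $(czU)^G$.
\begin{itemize}
\item For $D_4$ and $E_7$, take $z=1$.
\item For $E_6$, the group $Z(L)$ is connected, so the Lang--Steinberg theorem gives $z\in Z$ with $F(z)=cz$.
\item For $G_2$, take $z$ of order $q+1$. Then $(zU)^G=z^G$, and $F(z)=z^{-1}$ is conjugate to $z$.
\item For $F_4$, take $z$ of order $3$. Then $C_G(z)=A_2\tilde A_2$, and $(zU)^G$ is the union of the classes of $z$ and $zv$, with $v$ a root element of $\tilde A_2$. Both classes are $F$-stable, since $z$ is conjugate to $z^{-1}$.
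\end{itemize}
The map $F'(u,y)=(F(u),c^{-1}F(y))$ preserves $\Sigma(z,t)$, and hence preserves its unique closed orbit. By Lang--Steinberg it fixes a pair $(u,y)$ in this orbit. Since $C_G(t)$ is connected and our torus is self-centralizing, we may assume that $uy=t$. Then $u\ne1$, because $z$ is not regular. Put $H=\langle u,y\rangle\le\widetilde S$. We claim that $HZ(G)=\widetilde S$. If not, then $u$ lies in one of the overgroups in the table, and we exclude these in turn.

For $G_2$, the group $\PSL_2(13)$ has no element of order $5$. If $H\le\SL_3.2$ then $H\le\SL_3$, as $y$ and $t$ have odd order. Here $u$ is a transvection, and $y$ has a repeated eigenvalue because a long root is trivial on it. So $u$ and $y$ have a common eigenvector. Then $t$ has an eigenvalue of order dividing $q+1$, which is false.

For ${}^3D_4$, the involution $u$ would invert $t$, so that $u\cdot{}^tu$ would have order $q^4-q^2+1$. This contradicts (F4). For $E_6^\epsilon$, the group $\PSL_3^\epsilon(q^3)$ has a single class of involutions and contains a dihedral group of order $2(q^3+1)$. This also contradicts (F4).

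For $F_4$, the group $H$ would lie in a subsystem subgroup $D=B_4$ or $C_4$. Let $V$ be its natural $8$-dimensional module. By (F4), $\dim[V,u]$ is $2$ or $1$ respectively. Now $y$ commutes with the long factor $A_2$ of $C_G(y_{ss})$. Relative to a maximal torus of $D$ containing $y_{ss}$, the group $B_4$ contains all long roots, while $C_4$ contains one pair of roots from each long $A_2$. So $y$ commutes with a subsystem subgroup $\SL_3\le B_4$ or $\Sp_2\le C_4$, and has an eigenspace on $V$ of dimension at least $3$ or $2$ respectively. Hence $u$ and $y$ have a common eigenvector, which is fixed by $t^3$. But $t^3$ acts irreducibly on $\F_q^8$.

For $E_7$, suppose first that $u\in E_6T_1$. Then the unipotent elements $u$ and $y$ lie in $E_6$, whereas $t$ does not. So $u$ inverts $T_1$, and every element of $T_1$ is a product of two long root elements. By (F4) each such element centralizes a subgroup $D_6$, contradicting $C_G(T_1)=E_6T_1$. This proves the claim.

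Thus $H$ is $G$-irreducible and $C_G(H)=Z(G)$. Let $(u',y')$ be a generating pair as in (F5). It lies in $\Sigma(z,t)$ and has a closed orbit, so it equals ${}^g(u,y)$ for some $g\in G$. Both pairs are fixed by $F'$, so $g^{-1}F(g)\in Z(G)$ and $g\in HZ(G)$. Therefore (F5) realizes $\widetilde S/Z(G)$ over $\Qab(x)$. The fixed field of $S$ is cyclic of degree $1$ or $3$ over $\Qab(x)$, and it has at most two branch points because $u\in G^F$. So it is a rational function field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:e8}]
Let $q=2^n$ and choose $t\in\SU_8(q)\le E_7(q)$ of order $q^7+1$. Let $\ell$ be a primitive prime divisor of $2^{14n}-1$, and let $t_\ell$ be a power of $t$ of order $\ell$. The centralizer of $t_\ell$ is an $F$-stable Levi subgroup whose centre contains a torus of order $\Phi_{14}(q)$. This torus is a maximal torus of a subsystem subgroup $A_6$, and only one pair of roots is orthogonal to $A_6$. Hence $C_G(t_\ell)=C_G(t)=A_1T_7$, of dimension $10$.

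Take $(u,y)$ as in Theorem~\ref{thm:subreg}(a). We may assume that $uy=t$, and clearly $u\neq1$. Let $H=\langle u,y\rangle$, and let $N$ be generated by the five conjugates of $u$ under $\langle y\rangle$. Then $|H:N|$ divides $5$, so $t_\ell\in N$. By Theorem~\ref{thm:subreg}(b) and (F5), it is enough to show that $H=G^F$. Suppose instead that $H$ lies in a maximal subgroup $M$.

We use \cite[Theorem 8]{LS}, with the tables of \cite{LSS}. Since $\ell$ divides $|M|$, one of the following holds.
\begin{enumerate}
\item $M=X^F$, where $X$ is $D_8$, $A_8.2$, $A_1E_7$ or an $E_7$-parabolic subgroup.
\item $M$ is almost simple, and its socle is on the finite list of simple subgroups not of Lie type in characteristic $2$.
\item $M$ is almost simple, with socle of Lie type of untwisted rank at most $4$ over $\F_{2^a}$. Moreover either $2^a\le16$, or the socle is $\PSL_2(2^a)$ or $\Sz(2^a)$ with $2^a\le1312$.
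\end{enumerate}
In case (2), the only socles with a prime divisor congruent to $1$ modulo $14$ are $\PSL_2(29)$ and $Ru$, and these have no automorphism of order $q^7+1$. In case (3), the presence of $\ell$ forces $7\mid a$. So the socle is $\PSL_2(128)$ or $\Sz(128)$, and $q\le4$. Then $M$ has a single class of involutions and contains a dihedral group of order $2\cdot127$, contrary to (F4).

If $X=D_8$, then by (F4) the group $N$ fixes a $6$-space in the natural module. But the fixed space of $t_\ell$ has dimension $2$. If $X=A_8.2$ then $u\in A_8$, since otherwise $u$ interchanges two $84$-dimensional summands of $\g$, whereas $\dim[\g,u]\le58$. So $N$ lifts to a group generated by five transvections, which fixes a $4$-space in the natural module. Again the fixed space of an element of order $\ell$ has dimension $2$.

As $H$ is $G$-completely reducible, the remaining possibilities give $H\le A_1E_7$. We have $u\in E_7$, since otherwise $t_\ell\in N\le A_1$ would centralize $E_7$. So the factor $A_1$ centralizes $t_\ell$, hence $t$, and therefore $t,y\in E_7$. Thus $A_1$ lies in one factor $\SL(V_1)$ of $C_G(y)=\SL(V_1)\circ\SL(V_2)$. One eigenspace of $y$ on $\g$ is the tensor product of $\Lambda^2V_1$ with a $5$-dimensional space, and it contains $15$ copies of the natural $A_1$-module. So $y$ has a $15$-dimensional eigenspace on the $56$-dimensional $E_7$-module $V$. As $\dim[V,u]=12$, the elements $u$ and $y$ have a common eigenvector in $V$, and it is fixed by $N$. But no weight of $V$ is trivial on $t_\ell$, because $C_G(t_\ell)=A_1T_7$. This contradiction completes the proof.
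\end{proof}

\section{Braid orbits and Suzuki groups}\label{sec:suzuki}

This section contains the proof of Theorem~\ref{thm:suzuki}. The use of braid orbits of genus zero goes back to Fried and Matzat \cite[Chapter III]{MM}.

Let $q=2^{2m+1}\ge8$ and $G=\Sp_4(q)$. Write $(x_1,x_2)$ for the element of the diagonal torus $T$ with eigenvalues $x_1^{\pm1},x_2^{\pm1}$. The simple roots are $\alpha=x_2^2$ and $\beta=x_1/x_2$. Let $B^\pm$ be the corresponding pair of opposite Borel subgroups, and let $L_\alpha=\langle T,U_{\pm\alpha}\rangle$. Let $\theta$ be the automorphism of order $2$ with fixed group $S=\Sz(q)$. It interchanges $U_{\pm\alpha}$ with $U_{\pm\beta}$, and
\[
\theta(x_1,x_2)=\big((x_1x_2)^{2^m},(x_1/x_2)^{2^m}\big).
\]
Set $\widehat G=G\rtimes\langle\theta\rangle$ and $e=2^{m+1}$. Modulo $q-1$ we have $e^2\equiv2$, so $e$ and $e\pm1$ are units.

Let $\nu$ generate $\F_q^*$ and put $\mu=\nu^{1-e}$. Then $\theta$ inverts $g=(\mu,\nu)$ and centralizes $h=(\nu^{1+e},\nu)$. Since $\mu\ne\nu^{\pm1}$, the number $c=(\mu+\mu^{-1})/(\nu+\nu^{-1})$ differs from $1$. Define
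\[
u_0=\begin{pmatrix}c&c+1\\c+1&c\end{pmatrix}\in\langle U_{\pm\alpha}\rangle=\SL_2(q),\qquad y_0=u_0g,\qquad b_0=g\theta.
\]
Then $u_0$ is a transvection lying in neither $B^+$ nor $B^-$, the element $b_0$ is conjugate to $\theta$, and $b_0u_0y_0=\theta$. The element $y_0$ is semisimple with eigenvalues $\mu,\mu,\mu^{-1},\mu^{-1}$, and $\theta(y_0)$ has eigenvalues $\mu^e,\mu^{-e},1,1$.

Let $\Omega$ be the set of triples $(b,u,y)$ with $buy=\theta$ whose entries are $\widehat G$-conjugate to $b_0,u_0,y_0$ respectively. The group $S\times\langle\theta\rangle$ acts on $\Omega$ by conjugation. This commutes with the Hurwitz action of the pure braid group on three strands, whose centre acts through conjugation by $\theta$. Two of the standard generators act by
\[
\sigma_{12}(b,u,y)=({}^{bu}b,{}^{bu}u,y),\qquad\sigma_{23}(b,u,y)=(b,{}^{uy}u,{}^{uy}y).
\]
The third, $\sigma_{13}$, is the conjugate of $\sigma_{23}$ by the move $(b,u,y)\mapsto(u,ubu,y)$, so it replaces $y$ by ${}^{ubu}y$. Put $\omega=(b_0,u_0,y_0)$.

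\begin{lem}\label{lem:four}
The group $S\times\langle\theta\rangle$ acts freely on $\Omega$ with four orbits, represented by $\sigma_{12}^j\omega$ for $0\le j\le3$.
\end{lem}

\begin{proof}
Let $(b,u,y)\in\Omega$ and put $v=(bu)^2={}^bu\cdot u$. Then $y\,\theta(y)\,v=1$. The elements ${}^bu$ and $u$ are root elements of different lengths. They lie in root subgroups for a common maximal torus, and these are not opposite. So they generate a $2$-group, and $v$ is unipotent.

The group $\langle y,\theta(y)\rangle$ is absolutely irreducible on the natural module $V$. Indeed, $y\theta(y)$ has determinant $1$ on each composition factor. This excludes factors of dimension $1$, as $\mu\notin\{1,\mu^{\pm e}\}$. On a factor of dimension $2$ neither generator is scalar, so their eigenvalues must be $\mu^{\pm1}$ and $\mu^{\pm e}$. This cannot happen on two factors.

The centralizers of $y$ and $\theta(y)$ in $\GL_4$ have dimensions $8$ and $6$, in some order. Scott's inequality \cite{Scott} for $\operatorname{End}(V)$ bounds the sum of the three centralizer dimensions by $4^2+2$. Hence $v$ is regular unipotent and equality holds. This means that the triple $(y,\theta(y),v)$ is linearly rigid: its classes determine it up to conjugacy in $\GL_4(q)$ \cite{SV}. A matrix conjugating one such triple in $G$ to another is a symplectic similitude, so it has a unique scalar multiple in $G$.

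Exactly one of $y$ and $\theta(y)$ is $G$-conjugate to $y_0$. Suppose it is $y$. Then there is a unique $x\in G$ conjugating $(y,\theta(y))$ to $(y_0,\theta(y_0))$. Since $\theta(x)$ does the same, $x\in S$. Thus the action is free, and every orbit contains exactly one triple with $y=y_0$.

For such a triple, $bu=b_0u_0$. So $b$ is determined by $u$, and $v=(b_0u_0)^2$ is fixed. Consider the factorizations of $v$ as a short root element times a long root element. Both factors lie in the unique Sylow $2$-subgroup containing $v$. After conjugating in $G$ we may assume that $v=x_\beta(1)x_\alpha(1)$. The factors then have the form
\[
x_\beta(1)x_{\alpha+\beta}(a')x_{\alpha+2\beta}(a')\qquad\text{and}\qquad x_\alpha(1)x_{\alpha+\beta}(a)x_{\alpha+2\beta}(a^2),
\]
and their product is $v$ only if $a=a'=a^2$. So there are two such factorizations, and likewise two with the lengths reversed. Hence there are at most four choices for $u$. Finally, $\langle b_0,u_0\rangle$ is dihedral of order $16$, so the four triples $\sigma_{12}^j\omega$ are distinct.
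\end{proof}

\begin{lem}\label{lem:trans}
The pure braid group is transitive on $\Omega$.
\end{lem}

\begin{proof}
Let $\Omega_0$ be the braid orbit of $\omega$, and let $H$ be its stabilizer in $S$. By Lemma~\ref{lem:four}, $\Omega_0$ consists of the conjugates of the $\sigma_{12}^j\omega$ under $H\times\langle\theta\rangle$. So we must show that $H=S$.

The element $h$ centralizes $b_0$, and $h^{-1}g$ centralizes $L_\alpha$. As $u_0y_0=g$ and $u_0,y_0\in L_\alpha$, we obtain
\begin{equation}\label{eq:twist}
\sigma_{23}\,\omega={}^h\omega .
\end{equation}
So $H$ contains $h$, which has order $q-1$. The maximal subgroups of $S$ containing $h$ are $S\cap B^+$, $S\cap B^-$ and the dihedral group $N_S(\langle h\rangle)$ \cite{Suzuki}. The last of these normalizes $L_\alpha$. Hence if $H\ne S$, every $H$-conjugate of $y_0$ lies in one of the two parabolic subgroups $B^\pm L_\alpha$.

Now consider the triple ${}^\theta(\sigma_{13}\omega)\in\Omega_0$. Since $\theta u_0b_0u_0=\theta(y_0)u_0$, its last entry is
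\[
y^*=\theta(y_0)\cdot gu_0\cdot\theta(y_0)^{-1}.
\]
This is $G$-conjugate to $y_0$, so it is $H$-conjugate to $y_0$. For $B=B^+$ or $B^-$ we have $gu_0\in Bs_\alpha B$ and $\theta(y_0)\in Bs_\beta B$. Therefore $y^*\in Bs_\beta s_\alpha s_\beta B$, and so $y^*\notin BL_\alpha$. It follows that $H=S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:suzuki}]
Let $K=\Q(\zeta_{q-1}+\zeta_{q-1}^{-1})$ and $E=K(\tau)$. Consider the $\widehat G$-covers $C$ of the projective line over $\overline E$, not assumed connected, which are branched at $0,1,\tau,\infty$ with inertia classes those of $b_0,u_0,y_0,\theta$. Let $\mathcal Y$ be the set of isomorphism classes of pairs $(C,x)$, where $x\in C$ lies over $\infty$ and has stabilizer $\langle\theta\rangle$. The four classes are rational over $K$, so the absolute Galois group of $E$ acts on $\mathcal Y$ by the branch cycle lemma. This action commutes with that of $S$, which moves the point $x$.

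By Riemann's existence theorem, $\mathcal Y\cong\Omega/\langle\theta\rangle$ as $S$-sets. The absolute Galois group of $\overline K(\tau)$ acts through the braid action, and $\sigma_{12},\sigma_{23},\sigma_{13}$ give the inertia at the three degenerate values of $\tau$. By Lemma~\ref{lem:trans} this action is transitive. So $\mathcal Y$ corresponds to a field extension $E_1/E$ in which $K$ is algebraically closed. By Lemma~\ref{lem:four}, $S$ acts faithfully on $E_1$, and its fixed field $E_0$ has degree $4$ over $E$.

On the four orbits of $S$, the generator $\sigma_{12}$ acts as a $4$-cycle. The generator $\sigma_{23}$ preserves the $G$-classes of $u$ and $y$, so it preserves the parity of $j$ in Lemma~\ref{lem:four}. It also has a fixed point by \eqref{eq:twist}, so it is trivial or a transposition. The genus $\gamma$ of $E_0$ therefore satisfies $2\gamma-2\le-8+3+1+3$, whence $\gamma=0$. The totally ramified place given by $\sigma_{12}$ has degree $1$ over $K$. So $E_0$ is a rational function field over $K$, and $E_1/E_0$ is the required extension.
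\end{proof}

\section{Integrality and ramification}\label{sec:int}

We turn to Theorem~\ref{thm:levelt}, working over $\C$ until the final step. Let $s$ be an element of finite order with $C_G(s)=L$, lying in $Z$ if $G\ne E_8$. The $G$-orbits on $\Ob\times s^G$ correspond to the $L$-orbits on $\Ob$. Our aim is to show that $u\mapsto\chi(us)$ induces a finite unramified map from $\Ob\git L$ to affine space.

Call $u\in\cO$ \emph{free} if $C_L(u)$ is finite. By (F2) and (F3), if $u$ is free then
\begin{equation}\label{eq:free}
G\times\cO\to G,\ (g,u')\mapsto{}^g(u's),\ \text{ is smooth at }(1,u),\qquad\dim C_G(us)\le\dim\cO-\dim L.
\end{equation}
Recall from \cite{Steinberg} that $\chi$ is smooth at regular elements. The irregular elements form a closed set $G^{\rm irr}$ of pure codimension $3$, in which the semisimple elements are dense. For $\xi\in\g$, let $\cO^\xi$ be the set of elements of $\cO$ fixing $\xi$.

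\begin{lem}\label{lem:nilp}
Let $\xi\ne0$ be nilpotent. The codimension of $\cO^\xi$ in $\cO$ is at least $3,4,5,6,8,12$ for $G=G_2,D_4,F_4,E_6,E_7,E_8$ respectively. For $E_8$ it is at least $20$ if $\xi$ has type $2A_1$, and at least $24$ if $\overline{G\xi}$ contains the orbit $A_2$.
\end{lem}

\begin{proof}
The centralizer of a long root element lies in the parabolic subgroup normalizing its root subgroup. Let $\mathfrak m\oplus\mathfrak n$ be a Levi decomposition of the Lie algebra of this parabolic subgroup. Let $C$ be a nilpotent orbit in $\mathfrak m$. Then $G\xi\cap(C+\mathfrak n)$ is empty unless $C\subseteq\overline{G\xi}$, and its dimension is at most $\frac12(\dim G\xi+\dim C)$ \cite[Proposition 1.2]{Lusztig}. Now compute in two ways the dimension of $\{(u,\xi')\in\cO\times G\xi\mid u\text{ fixes }\xi'\}$. This shows that $\cO^\xi$ has codimension at least $\frac12(\dim G\xi-\dim C)$, where $C$ is a largest orbit of $\mathfrak m$ in $\overline{G\xi}$.

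For long root elements, the pairs $(\dim G\xi,\dim C)$ are $(6,0)$, $(10,2)$, $(16,6)$, $(22,10)$, $(34,18)$ and $(58,34)$. For $2A_1$ and $A_2$ in $E_8$ they are $(92,52)$ and $(114,66)$. The other cases follow because $\dim\cO^\xi$ is upper semicontinuous in $\xi$.
\end{proof}

Let $\cO_1$ be the open set of those $u\in\cO$ for which $C_G((us)_{ss})$ has semisimple rank at most $1$.

\begin{lem}\label{lem:nonfree}
If $G\ne E_8$, the non-free elements of $\cO_1$ have codimension at least $2$ in $\cO$. If $G=E_8$, then outside a set of dimension at most $53$ they lie in the sets $L\cdot(\cO\cap M)$, where $M\ge T$ is a Levi subgroup of type $E_7$ with $\dim(L\cap[M,M])=27$. These sets are irreducible, of dimension at most $54$.
\end{lem}

\begin{proof}
Let $u\in\cO_1$ be non-free, and suppose first that $C_L(u)^\circ$ is unipotent. Then $u$ fixes a nilpotent $\xi\ne0$ in the Lie algebra of $L$. As $(us)_{ss}$ also fixes $\xi$, the definition of $\cO_1$ shows that $\xi$ is a root element of $\g$. It is therefore a root element of a simple factor of $L$, and $\dim L\xi\le2,2,4,4,6,8$ in the six types. Since $u$ also fixes the multiples of $\xi$, such elements $u$ form a set of dimension at most $\dim L\xi-1+\dim\cO^\xi$. By Lemma~\ref{lem:nilp} its codimension is at least $2,3,2,3,3,5$ respectively.

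Otherwise $C_L(u)$ contains a non-trivial torus. Then an $L$-conjugate of $u$ lies in a proper Levi subgroup $M\ge T$, and so in a simple factor $M_1$ of $M$, of rank $r_1<r$. Put $\delta=\dim(\cO\cap M_1)-\dim(L\cap M_1)$. Then
\[
\dim L\cdot(\cO\cap M_1)\le\dim L-\dim(L\cap M)+\dim(\cO\cap M_1)\le\dim L+\delta-(r-r_1).
\]
In types $A$ and $C$ we have $\dim(\cO\cap M_1)=2r_1$, so $\delta\le r_1$. In general, $L\cap M_1$ has the dimension of the centralizer of an inner automorphism of $M_1$ of order dividing $5$. The least possible values are as follows \cite{Lawther}.
\[
\begin{array}{c|cccccccc}
M_1&A_7&B_3&D_4&D_5&D_6&D_7&E_6&E_7\\ \hline
\dim(\cO\cap M_1)&14&8&10&14&18&22&22&34\\
\dim(L\cap M_1)\ge&13&5&6&9&14&19&16&27
\end{array}
\]
So $\delta\le r_1$ always, and $\dim L\cdot(\cO\cap M_1)\le\dim L+r-2$. For $G=E_8$, equality requires $\delta=r_1=7$, and so $M_1=E_7$ and $\dim(L\cap M_1)=27$.
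\end{proof}

The arithmetic input is the following case of \cite[Theorem 1.2]{KP}. The condition on dimensions amounts to cohomological rigidity, by the Euler--Poincar\'e formula.

\begin{thm}[Klevdal--Patrikis]\label{thm:kp}
Let $g_1,g_2,g_3\in G(\C)$ be quasi-unipotent elements with product $1$ which generate a $G$-irreducible subgroup. If the dimensions of their classes add up to $2\dim G$, then the triple is conjugate to one in $G(\overline\Z)$, where $\overline\Z$ is the ring of algebraic integers.
\end{thm}

The next lemma turns this into a statement about families.

\begin{lem}\label{lem:torsion}
Let $A$ be a split torus and let $\phi$ be a rational function on $A$ over a number field $E$. Suppose that $\phi$ takes values in $\overline\Z$ at all torsion points of a dense open set. Then $\phi$ is a Laurent polynomial with coefficients in the ring of integers $\Z_E$.
\end{lem}

\begin{proof}
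If not, then $\phi$ has a pole on the regular scheme $\Spec\Z_E[A]$. Choose a closed point of the polar divisor at which $1/\phi$ is regular and vanishes. View it as a point of $A(\overline{\F}_p)$, using a suitable prime $\mathfrak p$ of $\overline\Z$. The torsion points reducing to it form a coset of $A[p^\infty]$, which is Zariski dense. At these points $1/\phi\equiv0$ modulo $\mathfrak p$, a contradiction.
\end{proof}

\begin{prop}\label{prop:key}
Let $A\le T$ be a subtorus, and let $W'\le W$ be a subgroup stabilizing $A$ such that $Q=A/W'$ is an affine space. Let $Y\subseteq\Ob$ be closed, irreducible and $L$-stable, with normalization $\widetilde Y$. Let $f\colon\widetilde Y\to Q$ be a dominant $L$-invariant morphism lifting $u\mapsto\chi(us)$. Suppose that $Y$ and $f$ are defined over $\overline\Q$, and that the following hold.\smallskip\\
(i) For every $u$ in a general fibre of $f$, the group $\langle u,s\rangle$ is $G$-irreducible and $\dim C_G(us)=\dim\cO-\dim L$.\smallskip\\
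(ii) The map $f$ is smooth at the general point of each prime divisor of $\widetilde Y$ which dominates a divisor of $Q$.\smallskip\\
Then $f$ induces an isomorphism $\widetilde Y\git L\to Q$.
\end{prop}

\begin{proof}
The elements $u$ in (i) are free. By \eqref{eq:free}, a general fibre of $f$ has dimension $\dim L$, so it is a finite union of orbits. Thus $X=\widetilde Y\git L$ is normal and generically finite over $Q$.

Regard $a\in\cR$ as the function $u\mapsto a(u,s)$ on $X$, and consider its characteristic polynomial over $\C(Q)$. The value of a coefficient at a general point of $A$ is, up to sign, an elementary symmetric function of the values of $a$ on the fibre. At torsion points this is an algebraic integer, by (i) and Theorem~\ref{thm:kp}. By Lemma~\ref{lem:torsion} the coefficients are regular on $A$, so $a$ is integral over $\C[Q]$. The set $G\cdot(Y\times\{s\})$ is closed in $G\times G$, so these functions span $\C[Y]^L$. As $\C[X]$ is integral over $\C[Y]^L$, the map $X\to Q$ is finite.

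The quotient map $\widetilde Y\to X$ is surjective, so each prime divisor of $X$ is dominated by a prime divisor of $\widetilde Y$. By (ii), a local equation for its image in $Q$ vanishes to order one on that divisor of $\widetilde Y$, and hence on the given divisor of $X$. So $X\to Q$ is unramified in codimension one. By purity of the branch locus it is \'etale. Since $Q$ is simply connected, it is an isomorphism.
\end{proof}

\begin{prop}\label{prop:char0}
If $G\ne E_8$, then $f(u)=\chi(us)$ induces an isomorphism $\Ob\git L\to T/W$.
\end{prop}

\begin{proof}
We first show that $\cO_1$ is non-empty. Let $\Psi$ be a standard subsystem of long roots, of type $A_1$ in $G_2$ and of type $A_2$ in $D_4$ and $F_4$. In $E_6$ and $E_7$ let it be the $A_4$ spanned by $\alpha_1,\ldots,\alpha_4$, in Bourbaki's numbering. The positive roots orthogonal to $\Psi$ have heights $\{3\}$, $\emptyset$, $\{1,7,8\}$, $\{1\}$, $\{1,2\}$ in the five types. So no root of $L$ lies in $\Psi$ or is orthogonal to $\Psi$. In particular, $s$ acts on the subgroup $\SL_n$ with root system $\Psi$ as a regular element. Let $T_\Psi=T\cap\SL_n$. Two distinct companion matrices of the same determinant differ by a transvection, so $(us)_{ss}$ can be made conjugate to any element of $sT_\Psi$. A general element of $sT_\Psi$ is regular in $G$, as required.

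By Lemma~\ref{lem:nonfree} and \eqref{eq:free}, all $u\in\cO_1$ outside a set of codimension $2$ are free and have $us$ regular. The map $f$ is smooth at such points. So $f$ is dominant. It satisfies condition (ii) of Proposition~\ref{prop:key}, because the complement of $\cO_1$ maps into a subset of $T/W$ of codimension $2$.

Suppose that $\langle u,s\rangle$ lies in a proper parabolic subgroup, and let $t\in T$ have $\chi(t)=f(u)$. Then $\varpi(wt)=\varpi(w's)$ for some fundamental weight $\varpi$ and some $w,w'\in W$. So condition (i) holds whenever $t$ is regular and satisfies none of these finitely many equations. Since $\Ob$ is normal, Proposition~\ref{prop:key} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levelt}]
Let $Z'$ be the open set of $z\in Z(\C)$ with $C_G(z)=L$. For such $z$ we have $(zU)^G=z^G$. By Proposition~\ref{prop:char0}, the map $Z'\times\Ob\git L\to Z'\times T/W$ is bijective over every torsion point of $Z'$. So it is birational. For each $a\in\cR$ there is therefore a rational function $P_a$ on $Z\times T/W$, defined over $\Q$, such that
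\begin{equation}\label{eq:identity}
a(u,y)=P_a(z,\chi(uy))\qquad(u\in\Ob,\ y\in zU).
\end{equation}
The conditions in the last paragraph of the previous proof define a dense open subset of $Z'\times T$. By Theorem~\ref{thm:kp} and Lemma~\ref{lem:torsion}, $P_a\in\Z[Z\times T]^W$. Write $u={}^gx_\gamma(c)$, with $\gamma$ the highest root. Then \eqref{eq:identity} is an equality of regular functions on the smooth $\Z$-scheme $G\times\mathbb A^1\times Z\times U$, so it holds in every characteristic. By (F1), $\Sigma(z,t)$ contains at most one closed orbit.

It remains to show that $\Sigma(z,t)$ is non-empty, and we may assume that $t\in T$. Let $R$ be a valuation ring of $\overline\Q$ with residue field $\overline{\F}_p$. The torsion points lifting $(z,t)$ are Zariski dense, so we can choose one, $(\tilde z,\tilde t)$, in the open set just mentioned. Proposition~\ref{prop:char0} and Theorem~\ref{thm:kp} give a pair $(u,y)\in\Sigma(\tilde z,\tilde t)$ with entries in $G(R)$. Since flag varieties are proper, $y$ is $G(R)$-conjugate into $\tilde zU(R)$, and $u$ is $G(R)$-conjugate into $x_\gamma(R)$. So the reduction of $(u,y)$ lies in $\Sigma(z,t)$.
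\end{proof}

\section{Irregular products in $E_8$}\label{sec:e8}

Finally we prove Theorem~\ref{thm:subreg}. Let $G=E_8$, again over $\C$ until the last step. We have $L=\SL(V_1)\circ\SL(V_2)$ with $\dim V_i=5$. The non-trivial eigenspaces of $s$ on $\g$ are $V_1\otimes\Lambda^2V_2$, $\Lambda^2V_1\otimes V_2^*$ and their duals. So the Weyl group $W_L$ is transitive on the $50$ roots taking a given non-trivial value at $s$.

For a root $\alpha$, let $M_\alpha=C_G(\alpha^\vee)$, a Levi subgroup $E_7T_1$. The roots of $L\cap M_\alpha$ have type $A_4A_2$ if $\alpha(s)=1$, and type $A_3A_2A_1$ otherwise. In the second case Proposition~\ref{prop:char0} applies to the component of $s$ in $E_7$, which we may take to have order $5$. It gives the following.

\smallskip
$(*)$ \emph{Let $t\in T$ with $\alpha(t)=\alpha(s)\ne1$. There is exactly one closed $(L\cap M_\alpha)$-orbit of elements $u\in\Ob\cap M_\alpha$ with $(us)_{ss}$ conjugate to $t$ in $M_\alpha$.}

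\begin{lem}\label{lem:red}
Let $u\in\Ob$ have a closed $L$-orbit, and let $N$ be the closed subgroup generated by the conjugates of $u$ under $\langle s\rangle$. If $N$ fixes a non-zero vector in $\g$, then an $L$-conjugate of $u$ lies in $M_\alpha$ for some root $\alpha$ with $\alpha(s)\ne1$.
\end{lem}

\begin{proof}
We may assume that $u\ne1$. By (F1), $N$ is reductive, and hence so is $C_G(N)^\circ\ne1$. Choose a maximal torus $T_0$ of $C_G(N)^\circ$ normalized by $s$. The proper Levi subgroup $C_G(T_0)$ has at most four simple factors, so $s$ normalizes each of them. One of them, say $M_1$, contains $u$ and hence $N$. By the maximality of $T_0$, the group $C_{M_1}(N)$ is finite.

Five transvections in $\SL_n$ with $n\ge6$ fix a non-zero vector, and five root elements of $\operatorname{SO}_n$ with $n\ge12$ fix a $2$-space. In both cases a reductive group generated by them has infinite centralizer. So $M_1$ has type $A_1$, $A_2$, $A_3$, $A_4$, $D_4$, $D_5$, $E_6$ or $E_7$. Then $M_2=C_G(M_1)^\circ$ has type $E_7$, $E_6$, $D_5$, $A_4$, $D_4$, $A_3$, $A_2$ or $A_1$ respectively. Having order $5$, the element $s$ induces inner automorphisms on $M_1$ and $M_2$. So it lies in a maximal torus of $M_1M_2$, which we may take to be $T$ after conjugating in $L$.

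If some root $\alpha$ of $M_2$ has $\alpha(s)\ne1$, we are done. Otherwise $M_2\le L$ has type $A_j$ with $j\le4$, and $\dim(L\cap M_1)=24+(4-j)^2$. But the inequality in \eqref{eq:free}, applied inside $M_1$, bounds this dimension by $27,16,9,4$ for $j=1,2,3,4$. This is a contradiction.
\end{proof}

Applying this to the closed orbit in the closure of a given orbit, we see that
\begin{equation}\label{eq:wall}
\text{if $\langle u,s\rangle$ is not $G$-irreducible, then some root takes a value of order $5$ at $(us)_{ss}$.}
\end{equation}
Let $I=\{u\in\Ob\mid us\in G^{\rm irr}\}$. Every irreducible component of $I$ is $L$-stable and has dimension at least $55$.

\begin{lem}\label{lem:origin}
If $u\in I$ has a closed $L$-orbit and $\chi(us)=\chi(s)$, then $u=1$.
\end{lem}

\begin{proof}
The element $us$ is conjugate to $sv_1v_2$, where $v_i\in\SL(V_i)$ is unipotent and at least one $v_i$ is irregular. Suppose that $v_1$ is irregular; the other case is symmetric. If $v_1$ has Jordan type $(4,1)$ and $v_2$ is regular, then $\Lambda^2v_2$ has type $(7,3)$, and the fixed space of $v_1v_2$ on $V_1\otimes\Lambda^2V_2$ has dimension $4+3+1+1=9$. By semicontinuity, in all cases $us$ has an eigenspace on $\g$ of dimension at least $9$, for an eigenvalue $\zeta$ of order $5$.

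For the triple $(u,\zeta^{-1}s,\zeta(us)^{-1})$ acting on $\g$, the sum in (F3) is at most $58+198+239<496$. This module is completely reducible, so the triple has a common fixed vector. By Lemma~\ref{lem:red} we may assume that $u\in M_\alpha$ with $\alpha(s)\ne1$.

Now $(us)_{ss}$ is conjugate in $M_\alpha$ to $ws$ for some $w\in W$, and $\alpha(ws)=\alpha(s)$. So $w^{-1}\alpha=w_1\alpha$ for some $w_1\in W_L$. Then $ww_1$ fixes $\alpha$, so it lies in the Weyl group of $M_\alpha$, and it maps $s$ to $ws$. Thus $(us)_{ss}$ is conjugate to $s$ in $M_\alpha$. The $(L\cap M_\alpha)$-orbit of $u$ is closed by (F1), so $(*)$ gives $u=1$.
\end{proof}

Fix a root $\beta$ of $\SL(V_1)$ and let $A=\ker\beta$. Then $s\in A$, and $A$ is a maximal torus of a simply connected subgroup $E_7$. So $Q=A/W(E_7)$ is an affine space. It is the normalization of the discriminant $D=\chi(A)=\chi(G^{\rm irr})$. Call a component $Y$ of $I$ \emph{dominant} if $u\mapsto\chi(us)$ maps it onto a dense subset of $D$. In that case the map lifts to $f\colon\widetilde Y\to Q$.

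\begin{lem}\label{lem:dominant}
Dominant components exist. For each of them, $f$ induces an isomorphism $\widetilde Y\git L\to Q$.
\end{lem}

\begin{proof}
Let $\alpha(s)\ne1$. A general $t\in T$ with $\alpha(t)=\alpha(s)$ is regular, so $(*)$ shows that $\cO\cap M_\alpha\not\subseteq I$. Lemma~\ref{lem:nonfree} now implies that
\begin{equation}\label{eq:53}
\text{the non-free elements of $I\cap\cO_1$ form a set of dimension at most $53$.}
\end{equation}
Let $\gamma\ne\pm\alpha$ be a root. The roots in the plane spanned by $\alpha$ and $\gamma$ form a system $A_2$ or $A_1A_1$. So if $t$ is general subject to $\gamma(t)=1$ and $\alpha(t)$ having order $5$, then $\pm\gamma$ are the only roots trivial on $t$.

Take such a $t$ with $\alpha(t)=\alpha(s)$ and with $\gamma$ not orthogonal to $\alpha$. It is regular in $M_\alpha$, so $(*)$ gives $u$ with $us$ conjugate to $t$. Then $u\in I\cap\cO_1$. By \eqref{eq:53}, a general point of a component of $I$ through $u$ is free. By \eqref{eq:free} this component is dominant.

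Now let $Y$ be any dominant component. Over a general point of $D$, the element $us$ is semisimple with centralizer $A_1T_7$, and $\langle u,s\rangle$ is $G$-irreducible by \eqref{eq:wall}. So condition (i) of Proposition~\ref{prop:key} holds, and $\dim Y=55$.

For condition (ii), let $u\in Y$ be the image of a general point of a prime divisor of $\widetilde Y$ which dominates a divisor of $Q$. Then $C_G((us)_{ss})$ has semisimple rank at most $2$. If $u$ were not free, then \eqref{eq:wall} and the observation about $\gamma$ above would give $u\in\cO_1$. This contradicts \eqref{eq:53}, as the divisor has dimension $54$. So $u$ is free, and $\dim C_G(us)=10$ by \eqref{eq:free}.

Normalization commutes with smooth base change. By \eqref{eq:free}, it is thus enough to show that the normalization of $G^{\rm irr}$ is smooth over $Q$ at the points above $us$. Luna's slice theorem at $(us)_{ss}$ reduces this to three cases, in which $v$ denotes a transvection.
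\begin{itemize}
\item The element $1\in\SL_2$. Locally, the irregular set and the discriminant are both points.
\item The element $(1,v)\in\SL_2\times\SL_2$. Locally, the irregular set is $\{1\}\times\SL_2$, and the map is the trace.
\item The element $v\in\SL_3$. Locally, the irregular set consists of the matrices $\lambda(1+X)$ with $\rank X=1$ and $\lambda^3(1+\operatorname{tr}X)=1$, and the map is $\lambda$.
\end{itemize}
The map is smooth in each case, so Proposition~\ref{prop:key} applies.
\end{proof}

\begin{lem}\label{lem:unique}
There is only one dominant component.
\end{lem}

\begin{proof}
We show that all dominant components share one analytic branch at $u=1$. Write $\Ob=\exp\mathfrak o$, where the cone $\mathfrak o\subseteq\g$ is the closure of the minimal nilpotent orbit. Let $\pi_i\colon\g\to\mathfrak{sl}(V_i)$ be the $L$-equivariant projection. By the inverse function theorem, for small $X\in\g$ the element $\exp(X)s$ is conjugate to $\exp(\nu_1(X)+\nu_2(X))s$, where $\nu_i(X)\in\mathfrak{sl}(V_i)$ is analytic in $X$ and $\nu_i(X)=\pi_i(X)+O(|X|^2)$. It is irregular if and only if some $\nu_i(X)$ has an eigenspace of dimension at least $2$. Use the $4\times4$ minors to define a scheme $J_0$, and an analytic germ $J$ at the origin, by
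\begin{align*}
J_0&=\{(X,\lambda)\in\mathfrak o\times\C\mid\rank(\pi_1(X)-\lambda)\le3\},\\
J&=\{(X,\lambda)\in\mathfrak o\times\C\mid\rank(\nu_1(X)-\lambda)\le3\}.
\end{align*}
All their components have dimension at least $59-4=55$.

We claim that $J_0$ is integral of dimension $55$. By the Killing form, $\pi_1|_{\mathfrak o}$ is smooth at $X\ne0$ exactly when $X$ has finite stabilizer in $\SL(V_1)$. The other points $X$ are estimated as in Lemma~\ref{lem:nonfree}. By Lemma~\ref{lem:nilp}, those centralized by a non-zero nilpotent element of $\mathfrak{sl}(V_1)$ form a set of dimension at most $8-1+46$, $12-1+38$ or $20-1+34$, according as its Jordan type is $(2,1^3)$, $(2^2,1)$ or larger. Those centralized by a non-trivial torus lie in a simple factor $M_1$ of its centralizer. They contribute at most $22+20$ if $M_1\ne E_7$. If $M_1=E_7$ then the torus is the image of a coroot, and they contribute at most $34+14$.

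So the map $(X,\lambda)\mapsto\pi_1(X)-\lambda\in\mathfrak{gl}(V_1)$ is smooth at all points of $J_0$ outside a set of dimension $53$. The matrices of rank at most $3$ form a variety of codimension $4$ which is non-singular in codimension one. Hence $J_0$ has pure dimension $55$ and is non-singular in codimension one. It is a determinantal subscheme of the expected codimension in the Cohen--Macaulay variety $\mathfrak o\times\C$, so it is Cohen--Macaulay \cite{HE}. Therefore $J_0$ is normal. Being a cone it is connected, and the claim follows.

The tangent cone of $J$ is a closed subscheme of $J_0$ of dimension at least $55$, so it equals $J_0$. It follows that the germ $J$ is irreducible. Hence there is a component $Y_1$ of $I$ which contains $\exp X$ for all small $X\in\mathfrak o$ with $\nu_1(X)$ irregular.

Let $Y$ be a dominant component. Lemma~\ref{lem:dominant} gives a morphism $A\to Y\git L\subseteq\mathfrak o\git L$, which sends $s$ to the origin by Lemma~\ref{lem:origin}. The points of $Y$ over a general $t\in A$ form a single closed orbit with finite stabilizers, and this orbit is a whole fibre of $\mathfrak o\to\mathfrak o\git L$. That quotient map sends neighbourhoods of $0$ to neighbourhoods of the origin. So if $t$ is close to $s$, the orbit contains $\exp X$ with $X$ small. The stabilizer of $s$ in $W$ is $W_L$, so the $\nu_i(X)$ have the same eigenvalues as the two components of $\log(ts^{-1})$. In particular $\nu_2(X)$ has distinct eigenvalues. Hence $\nu_1(X)$ is irregular, and the orbit lies in $Y_1$. These orbits are Zariski dense in $Y$, so $Y=Y_1$.
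\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subreg}]
By Lemmas~\ref{lem:dominant} and~\ref{lem:unique}, for general $\tilde t\in A(\C)$ the pairs in $\cO\times s^G$ with product conjugate to $\tilde t$ form a single orbit, and they generate $G$-irreducible subgroups. Each $a\in\cR$ takes the value $P_a(\tilde t)$ on this orbit, for some $P_a\in\C[A]^{W(E_7)}$. The classes $\cO$ and $s^G$ are defined over $\Q$, hence so is $P_a$. By Theorem~\ref{thm:kp} and Lemma~\ref{lem:torsion}, $P_a$ has integer coefficients.

Now let $t\in G^F$ be as in the theorem. It is conjugate to some $t'\in A(\overline{\F}_p)$. Only the roots $\pm\beta$ are trivial on $t'$, so $t'$ is unique up to $W(E_7)$. Hence $F(t')$ is conjugate to $t'$ under $W(E_7)$, and $P_a(t')\in\F_q$ for all $a$. Let $R$ be a valuation ring of $\overline\Q$ with residue field $\overline{\F}_p$, and choose a general torsion point $\tilde t\in A(R)$ lifting $t'$.

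(a) By Theorem~\ref{thm:kp}, the orbit belonging to $\tilde t$ contains a pair with entries in $G(R)$. Let $(u,y)$ be its reduction. As before, $u\in\Ob$. We have $y^5=1$ and $\chi(y)=\chi(s)$, so $y\in s^G$. Also $\chi(uy)=\chi(t)$, and $\dim C_G(uy)\ge10$ by semicontinuity, so $uy\in t^G$. Thus $(u,y)\in\Sigma$. As $\Sigma$ is closed, it contains a closed orbit on which each $a\in\cR$ takes the value $P_a(t')\in\F_q$. By (F1) this orbit is $F$-stable, and by Lang--Steinberg it contains a pair fixed by $F$.

(b) Let $(u,y)\in\Sigma$ generate $G^F$, so that $[\g,\langle u,y\rangle]=\g$. Consider the morphism $G^3\to G$ over $R$ given by
\[
(g_1,g_2,g_3)\mapsto{}^{g_1}x_\beta(1)\cdot{}^{g_2}s\cdot{}^{g_3}\tilde t^{\,-1}.
\]
The triple $(u,y,(uy)^{-1})$ gives a point of the special fibre lying over $1$, and by (F2) the morphism is smooth there. Since $R$ is Henselian, this point lifts to an $R$-point over $1$. So $(u,y)$ is the reduction of a pair in the orbit belonging to $\tilde t$, and $a(u,y)=P_a(t')$ for all $a\in\cR$. The group $G^F$ is $G$-irreducible, so by (F1) any two such pairs are conjugate by some $g\in G$. Finally $g^{-1}F(g)\in C_G(G^F)=1$, so $g\in G^F$.
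\end{proof}

\end{document}
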